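\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definitions}[theorem]{Definitions}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\F}{\mathbb F_2}

\begin{document}
\title[Cut-and-paste and the slice-Bennequin inequality]
{Cut-and-paste, parity,\\ and the slice-Bennequin inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short elementary proof of the slice-Bennequin inequality for all
links. A surface in the $4$-ball is projected to the $3$-ball and smoothed along
its double curves. A count modulo $2$ shows that one of the resulting surfaces
has few components, and the inequality follows. The proof uses no gauge theory,
no link homology, and no Reidemeister moves. Its only input is general position.
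\end{abstract}

\maketitle

\section{Cut-and-paste and the slice-Bennequin inequality}

In~\cite{Rudolph} Lee Rudolph derived the slice-Bennequin inequality from the
gauge-theoretic work of Kronheimer and Mrowka~\cite{KM}. Alexander
Shumakovitch~\cite{Shumakovitch} and Olga Plamenevskaya~\cite{Plamenevskaya}
later obtained it from the invariant $s$ of Jacob Rasmussen~\cite{Rasmussen}.
We prove it directly, in its known form for arbitrary diagrams.

For an oriented link $L\subset S^3$, let $\chi_s(L)$ be the maximum of
$\chi(\Sigma)$ over compact oriented surfaces $\Sigma$, smoothly and properly
embedded in $B^4$, that have boundary $L$ and no closed components. We write
$w(D)$ for the writhe of an oriented diagram $D$ and $O(D)$ for the number of
its Seifert circles.

\begin{theorem}\label{thm:main}
If $D$ is a diagram of an oriented link $L$, then
\begin{equation}
\chi_s(L)\le O(D)-|w(D)|.
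\end{equation}
\end{theorem}

A closed braid diagram has one Seifert circle for each strand, so this contains
the inequality as stated in~\cite{Rudolph,Shumakovitch}.

\begin{corollary}[Slice-Bennequin inequality]\label{cor:sB}
The closure $\widehat\beta$ of any braid $\beta$ on $k$ strands satisfies
$\chi_s(\widehat\beta)\le k-w(\beta)$.
\end{corollary}

The proof of Theorem~\ref{thm:main} rests on two lemmas. The first concerns one
diagram with six crossings, and the second is a parity count. We begin by
describing the objects to be counted.

\subsection*{The projection}
Fix a surface $\Sigma$ as above. Write $B^4=B^3\times[-1,1]$, with corners
rounded, so that $L$ lies in $S^2\times(-1,1)$ and projects to $D\subset S^2$,
and $\Sigma$ is radial near $L$. We call the last coordinate the \emph{height}.

By general position (\cite{Whitney}, see also~\cite[Chapter~1]{CS-book}), an
arbitrarily $C^1$-small perturbation, fixed near $L$, makes the projection
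$p\colon\Sigma\to B^3$ generic. This means that near each interior point the
image is modelled on one, two, or three coordinate planes, or on the
\emph{branch point} $(x,y)\mapsto(x,xy,y^2)$, which is a cone over a
figure-eight curve. The perturbed surface is still embedded in $B^4$, so sheets
that cross in $B^3$ are ordered by height.

Let there be $t$ triple points and $b$ branch points. Remove from $B^3$ a small
open ball around each of them, call the result $M$, and put $F=p^{-1}(M)$. Thus
$F$ is $\Sigma$ with $3t+b$ open disks removed. Every component of $F$ meets
$L$, and
\begin{equation}\label{eq:chi}
\chi(F)=\chi(\Sigma)-3t-b.
\end{equation}
On each boundary sphere $v$ of $M$, the curves $p(\partial F)$ and their heights
form an oriented link diagram $D_v$. On the outer sphere this is $D$. Around a
branch point it is a figure-eight curve with one crossing. Around a triple point
it consists of the three coordinate great circles, \emph{stacked}: there is a
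top, a middle, and a bottom circle.

The double points of $p|_F$ form disjoint arcs and circles, the \emph{double
curves}. The ends of the arcs are exactly the crossings of the diagrams $D_v$.
Near a double curve, $p(F)$ is the product of the curve with a cross. This holds
for closed curves too, because the heights and the orientation of $F$ tell the
four arms apart. Hence each double curve can be smoothed in two ways, according
to the two smoothings of the cross.

Orient $M$ and give each sphere $v$ the boundary orientation. The two smoothings
of a crossing then have their usual labels A and B: the A-smoothing joins the
faces that lie ahead on the left and behind on the right as one walks along the
upper strand, in either direction. The Seifert smoothing is A at a positive
crossing and B at a negative one. Sliding the cross from one end of a double arc
to the other preserves the order of heights and reverses the boundary
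orientation. Therefore
\begin{equation}\label{eq:AB}
\text{each smoothing of a double arc is A at one end and B at the other.}
\end{equation}

Applied to the smoothing that respects the orientation of $F$, this shows that
the two ends of an arc have opposite signs. So $\sum_v w(D_v)=0$. Stacked
circles are pairwise unlinked and have writhe $0$. Call a branch point positive
or negative according to the sign of its crossing, and let $b_+$ and $b_-$ be
the numbers of each kind. Then $|w(D)|=|b_--b_+|$. Reversing the orientation of
$M$ exchanges $b_+$ and $b_-$, and we choose it so that
\begin{equation}\label{eq:writhe}
|w(D)|=b_--b_+.
\end{equation}

\begin{definitions}
1.~A \emph{state} of a diagram is a choice of smoothing at every crossing. A
\emph{resolution} is a choice of smoothing along every double curve. It turns
$p(F)$ into a surface $S$ embedded in $M$, whose boundary consists of a state of
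each $D_v$. We have $\chi(S)=\chi(F)$, since $S$ is obtained by cutting $F$
along arcs and circles and gluing the cuts together in different pairs.

\noindent
2.~A \emph{marking} of a diagram, viewed as a $4$-valent graph, is an arbitrary
choice of orientation on each edge. A \emph{marking} of $F$ is an arbitrary
choice of orientation on each of the pieces into which the preimages of the
double curves cut $F$. It induces a marking of every $D_v$.

\noindent
3.~A smoothing \emph{fits} a marking if the orientations match across it. A
state or a resolution fits a marking if all of its smoothings do. Thus the
markings that a resolution $S$ fits are precisely the orientations of $S$.
\end{definitions}

A smoothing of a marked crossing fits if and only if it joins incoming edges to
outgoing ones. So there are three possibilities:
\begin{itemize}
\item the orientations continue along both strands and exactly one smoothing
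fits, in which case we call the crossing \emph{straight};
\item the four edges point alternately in and out and both smoothings fit, in
which case we call the crossing \emph{free};
\item neither smoothing fits.
\end{itemize}
The same terms apply to a double curve, through its cross-section. A double arc
is of the same kind as each of its ends.

\subsection*{Ten states at a triple point}
Say that a state lies \emph{below} a state $H$ if it is obtained from $H$ by
changing exactly one B-smoothing into an A-smoothing.

\begin{lemma}\label{lem:triple}
The diagram of three stacked great circles on an oriented sphere has a set of
states, to be called \emph{admissible}, with the following properties.
\begin{enumerate}
\item[(a)] Every admissible state has three circles.
\item[(b)] For every orientation of the great circles, the Seifert state is
admissible.
\item[(c)] If an arbitrary state $H$ fits a marking $m$, then the number of
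admissible states that lie below $H$ and fit $m$ is even.
\end{enumerate}
\end{lemma}

\begin{proof}
Colour the eight faces in checkerboard fashion. At each crossing the B-smoothing
joins two faces of the same colour. This colour alternates from crossing to
crossing along the top circle, which is always the upper strand, and likewise
along the bottom circle. Each circle meets the other two alternately. Hence the
colour is the same, say black, at the four crossings on the middle circle, and
it is white at the two antipodal crossings of the top and bottom circles.

Take a vertex in each black face and an edge through each crossing. This gives
the complete graph $K_4$, drawn on the sphere as a tetrahedron. The two
antipodal crossings above give disjoint edges, which we call \emph{diagonals}.
The other four edges form a square, and we call them \emph{sides}. Record a
state by the subgraph that has all four vertices and whose edges are the
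crossings at which black faces are joined. The circles of the state are the
boundary of a regular neighbourhood of this subgraph. Changing B into A means
deleting a side or adding a diagonal.

Fix two opposite sides $e$ and $e'$. The admissible states are
\begin{itemize}
\item the four triangles (each with an isolated fourth vertex);
\item the four graphs obtained from $K_4$ by deleting a side;
\item the two one-edge graphs $\{e\}$ and $\{e'\}$.
\end{itemize}
Each of them has three circles, which is~(a).

Given orientations of the great circles, one face lies to the left of all three
and the antipodal face lies to the right of all three. The boundaries of these
two faces are Seifert circles, and their corners account for all six crossings.
One of the two faces is black and gives an isolated vertex. The other is white
and is enclosed by a triangle. This proves~(b).

Every admissible state has exactly three B-smoothings, so in~(c) we may assume
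that $H$ has four. All such $H$ are listed here.
\begin{center}
\smallskip
\begin{tabular}{|l|l|}
\hline
edges of $H$ & admissible states below $H$\\
\hline\hline
two opposite sides & both $\{e\}$ and $\{e'\}$, or none\\
two adjacent sides & one triangle, and one of $\{e\}$, $\{e'\}$\\
three sides and a diagonal & one triangle, and one $K_4$ minus a side\\
all of $K_4$ & the four graphs $K_4$ minus a side\\
\hline
\end{tabular}
\smallskip
\end{center}
In the first three rows $H$ has two circles, so each listed state arises by
splitting a circle of $H$ in two. Such a change always fits $m$, because
reconnecting an oriented circle against its orientation leaves a single circle.
The number in~(c) is therefore $0$ or $2$.

In the last row the circles of $H$ bound the four white faces. For a white face
$f$, let $\varepsilon_f\in\F$ be $0$ if $m$ gives its circle the boundary
orientation, and $1$ otherwise. Deleting a side joins two white faces $f$ and
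$f'$, and the result fits $m$ if and only if $\varepsilon_f=\varepsilon_{f'}$.
Each face of the tetrahedron has exactly two sides among its edges. So, modulo
$2$, the number in~(c) is
\[
\sum_{\text{sides}}(1+\varepsilon_f+\varepsilon_{f'})
=4+2\sum_f\varepsilon_f=0.\qedhere
\]
\end{proof}

\subsection*{The parity count}
Fix a set of admissible states at each triple point. On every other boundary
sphere of $M$, declare only the Seifert state admissible. It has $O(D)$ circles
on the outer sphere and two circles at a branch point.

A resolution is \emph{admissible} if its states on all the spheres are
admissible. A marking of $F$ is \emph{admissible} if it induces the given
orientation of $D$ and the crossing at every positive branch point is straight.

\begin{lemma}\label{lem:parity}
The number of pairs $(S,m)$ in which $m$ is an admissible marking and $S$ is an
admissible resolution that fits $m$ is odd.
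\end{lemma}

\begin{proof}
Fix an admissible marking $m$, and let $N(m)$ be the number of admissible
resolutions that fit it. We may assume that every double curve is straight or
free, since otherwise $N(m)=0$. Let $\Gamma$ be the set of free curves.

If $\Gamma$ is empty, then $m$ is an orientation of $F$. It agrees with the
given orientation along $L$, and hence everywhere, because every component of
$F$ meets $L$. Conversely, the given orientation is an admissible marking, and
exactly one resolution fits it. The states of this resolution are Seifert
states, so it is admissible by Lemma~\ref{lem:triple}(b). This accounts for
exactly one pair.

It remains to show that $N(m)$ is even when $\Gamma$ is not empty. If $\Gamma$
contains a closed curve, then changing the smoothing along that curve pairs off
the resolutions being counted. So assume that $\Gamma$ consists of arcs.

For each sphere $v$, take a variable $x_c$ for every free crossing $c$ of $D_v$,
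and work in the commutative $\F$-algebra with these generators and the relations
$x_c^2=0$. To a state of $D_v$ that fits $m$, assign the product of the $x_c$
over its B-smoothed free crossings. This is a bijection between the states that
fit $m$ and the square-free monomials. Let $W_v$ be the sum of the monomials of
the admissible states that fit $m$, and let $\ell_v=\sum_c x_c$. We claim that
\begin{equation}\label{eq:cycle}
\ell_vW_v=0\quad\text{for every }v.
\end{equation}
If $D_v$ has no free crossings, then $\ell_v=0$. This covers the outer sphere
and the positive branch points. At a negative branch point the Seifert smoothing
is B, so if its crossing $c$ is free, then $\ell_vW_v=x_c^2=0$. At a triple
point, the coefficient in $\ell_vW_v$ of the monomial of a state $H$ is the even
number in Lemma~\ref{lem:triple}(c). This proves~\eqref{eq:cycle}.

Choose a sphere $u$ that has a free crossing $c$. Write $\ell_u=x_c+\ell'$ and
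$W_u=x_cU+V$, where $\ell'$, $U$, and $V$ do not involve $x_c$. The terms
of~\eqref{eq:cycle} that contain $x_c$ give $V=\ell'U$. Hence $W_u=\ell_uU$.

Now map all these algebras to $\F[x_\gamma:\gamma\in\Gamma]/(x_\gamma^2)$ by
sending $x_c$ to $x_\gamma$, where $\gamma$ is the arc that ends at $c$. We keep
the same letters for the images. By~\eqref{eq:AB}, a collection of states
fitting $m$, one on each sphere, comes from a resolution fitting $m$ if and only
if every $\gamma\in\Gamma$ is B-smoothed at exactly one end. That resolution is
then unique. So $N(m)$ is congruent modulo $2$ to the coefficient of
$\prod_{\gamma\in\Gamma}x_\gamma$ in $\prod_vW_v$. But every arc has two ends,
so $\sum_v\ell_v=0$, and~\eqref{eq:cycle} gives
\[
\prod_vW_v=U\,\ell_u\prod_{v\ne u}W_v
=U\Bigl(\sum_{v\ne u}\ell_v\Bigr)\prod_{v\ne u}W_v=0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
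By Lemma~\ref{lem:parity}, some admissible resolution $S$ fits an odd number of
admissible markings. In particular, $S$ is orientable. If it has $r$ components,
then its orientations form an affine space of dimension $r$ over $\F$. The
admissible ones are the solutions of $O(D)+b_+$ affine equations. Indeed, each
Seifert circle of $D$ must receive its given orientation, and the two circles at
each positive branch point must both agree or both disagree with the given
orientation of the figure-eight curve. An affine space over $\F$ with an odd
number of points has dimension $0$. Therefore
\[
r\le O(D)+b_+.
\]
By Lemma~\ref{lem:triple}(a), $S$ has $O(D)+2b+3t$ boundary circles. A connected
surface with $n$ boundary circles has Euler characteristic at most $2-n$. Hence,
by~\eqref{eq:chi},
\[
\chi(\Sigma)-3t-b=\chi(S)\le2r-\bigl(O(D)+2b+3t\bigr).
\]
Together with $b=b_++b_-$ and~\eqref{eq:writhe}, these two inequalities give
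\[
\chi(\Sigma)\le2r-O(D)-b\le O(D)+b_+-b_-=O(D)-|w(D)|.\qedhere
\]
\end{proof}

\begin{remark}
The deductions in~\cite{Shumakovitch,Plamenevskaya} are short because they start
from Rasmussen's genus bound. That bound needs the Khovanov--Lee complex, its
filtered invariance under the three Reidemeister moves, Lee's calculation of its
homology~\cite{Lee}, and the behaviour of Lee's generators under Reidemeister
and Morse moves. Taketo Sano~\cite{Sano} replaces the filtration by a
divisibility, but keeps the homology theory and its invariance. The approach of
Charles Livingston~\cite{Livingston} rests on knot Floer homology, and the
combinatorial genus bound of Sucharit Sarkar~\cite{Sarkar} rests on its grid
version. In the proof above no invariant is constructed, so there is no
invariance to prove. The surface is not decomposed into elementary cobordisms,
and links need no separate treatment.
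\end{remark}

\begin{remark}
Although logically independent of Rasmussen's proof, ours was found by unwinding
it in Dror Bar-Natan's theory~\cite{BarNatan} over $\F$, and it owes several
ideas to that subject. Counting orientations of a surface without closed
components comes from~\cite[Section~4]{Rasmussen}. The role of the Seifert state
goes back to~\cite{Lee,Plamenevskaya}. Markings of diagrams are equivalent to
the edge colourings with which Stephan Wehrli~\cite{Wehrli} and Bar-Natan and
Scott Morrison~\cite{BNM} reproved Lee's theorem, and the cancellation in
Lemma~\ref{lem:parity} is an analogue of theirs. The sum of the ten states in
Lemma~\ref{lem:triple} is a cycle that encodes a chain map for the third
Reidemeister move. What we add is the passage to a single count on the projected
surface, in which this one cycle is enough and a count of components takes the
place of the quantum filtration.
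\end{remark}

\begin{remark}
Smoothing the double curves of a projected surface is a classical operation.
Scott Carter and Masahico Saito~\cite{CS-Seifert} used it to construct Seifert
solids, and general states of surface diagrams, including their behaviour at
triple points, are studied in~\cite{KKKMN}. Formula~\eqref{eq:writhe} is a
relative form of the known count of branch points with signs
(see~\cite{CS-book}). The preprint~\cite{geometric} proposed to determine the
slice genus of positive knots from the singularities of a generic projection.
We have not verified its argument and use nothing from it.
\end{remark}

\section{Quasipositivity and sliceness of knots}

We recall how the standard applications, due to Rudolph~\cite{Rudolph}, follow.
A braid is \emph{quasipositive} with $n$ bands if it is a product of $n$
conjugates of the standard generators $\sigma_i$. It is \emph{strongly
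quasipositive} if each factor is one of the elements
$\sigma_{i,j}=(\sigma_i\cdots\sigma_{j-2})\sigma_{j-1}
(\sigma_i\cdots\sigma_{j-2})^{-1}$ with $i<j$. We write $g$ and $g_s$ for the
genus and the smooth slice genus of a knot.

\begin{proposition}\label{prop:qp}
If a knot $K$ is the closure of a quasipositive braid with $k$ strands and $n$
bands, then $2g_s(K)=n-k+1$. If the braid is strongly quasipositive, then also
$g(K)=g_s(K)$.
\end{proposition}

\begin{proof}
The writhe is $n$, so $1-2g_s(K)\le k-n$ by Corollary~\ref{cor:sB}. Deleting the
central generator of a factor is an oriented band move, and $n$ such moves leave
the trivial braid, whose closure bounds $k$ disks. This gives a surface in $B^4$
with boundary $K$ and Euler characteristic $k-n$. In the strongly quasipositive
case such a surface exists in $S^3$: take $k$ parallel disks, and join the
$i$-th to the $j$-th by a half-twisted band for each factor $\sigma_{i,j}$.
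\end{proof}

For coprime $p,q>0$, the braid $(\sigma_1\cdots\sigma_{p-1})^q$ shows that the
$(p,q)$-torus knot has slice genus $(p-1)(q-1)/2$. This is the Milnor conjecture
for torus knots, first proved in~\cite{KM}.

\begin{corollary}[cf.~\cite{Rudolph}]
The $(-3,5,7)$-pretzel knot bounds a locally flat disk in $B^4$, but no smooth
disk.
\end{corollary}

\begin{proof}
Its Alexander polynomial is $1$, and by Freedman's theorem every such knot
bounds a locally flat disk~\cite[Theorem~11.7B]{FQ}. It is also the closure of
$\sigma_1\sigma_2\sigma_{2,4}\sigma_{3,6}\sigma_{1,4}\sigma_5\sigma_{2,5}$
(see~\cite[Figure~1]{Shumakovitch}), which has six strands and seven bands. So
$g_s=1$ by Proposition~\ref{prop:qp}.
\end{proof}

\begin{remark}
Besides proving the slice-Bennequin inequality, \cite{Shumakovitch} bounds $s$
in terms of a diagram, evaluates it on quasipositive knots, and finds by
computer $82$ knots with Alexander polynomial $1$ and $s\ne0$. Those results
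concern the invariant $s$ itself, and we do not reprove them.
\end{remark}

\end{document}
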